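\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\M}{\mathrm{M}}
\newcommand{\Msa}{\mathrm{M}_d(\mathbb{C})_{\rm sa}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\spc}{\mathrm{sp}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\Xf}{X_{\rm free}}
\newcommand{\Ff}{F_{\rm free}}
\newcommand{\muf}{\mu_{\rm free}}
\newcommand{\Ng}{N_{\rm g}}

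\begin{document}

\title{Optimal error bounds for intrinsic freeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a $d\times d$ self-adjoint random matrix whose entries are jointly
Gaussian, with arbitrary mean and covariance. Bandeira, Boedihardjo and
van Handel showed that the spectrum of $X$ is governed by a deterministic
operator $\Xf$, and asked whether
$\EE\|X\|\le\|\Xf\|+Cv(X)\sqrt{\log d}$, where $v(X)^2$ is the norm of the
covariance matrix of the entries. We prove this inequality as a special case
of a two-sided bound on all eigenvalues: with high probability, every
eigenvalue of $X$ lies within $Cv(X)\sqrt{\log d}$ of the corresponding
quantiles of $\Xf$. The error is optimal up to the universal constant $C$.
It follows that the two spectra are equally close in Hausdorff distance, and
that strong asymptotic freeness holds under the optimal condition
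$v=o((\log d)^{-1/2})$. The proof applies a maximum principle to an exact
parabolic equation for the eigenvalue counting function of the free model.
\end{abstract}

\maketitle

\section{Introduction}

A Gaussian random matrix with a general covariance structure need have no
independent entries, no symmetries, and no natural limit as the dimension
grows. It has nevertheless become clear in recent years that its spectrum can
often be read off from a deterministic operator supplied by free probability.
This phenomenon is known as intrinsic freeness. The purpose of this paper is
to determine the order of the error in this approximation.

\subsection{Matrix concentration and free probability}

Every $d\times d$ self-adjoint matrix with jointly Gaussian entries has a
representation, and an associated free model, of the form
\begin{equation}
\label{eq:model}
 X=A_0+\sum_{i=1}^n g_iA_i,\qquad\quad
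 \Xf=A_0\otimes\id+\sum_{i=1}^n A_i\otimes s_i.
\end{equation}
Here $A_i\in\Msa$ are deterministic, $g_i$ are i.i.d.\ standard Gaussians, and
$s_1,\ldots,s_n$ is a free semicircular family. We write
\[
 \sigma(X)^2=\Big\|\sum_{i=1}^nA_i^2\Big\|,\qquad\quad
 v(X)^2=\|\mathrm{Cov}(X)\|,
\]
where $\mathrm{Cov}(X)$ is the $d^2\times d^2$ covariance matrix of the
entries of $X$.

When $A_0=0$, the noncommutative Khintchine inequality \cite[\S9.8]{Pis03}
places $\EE\|X\|$ between constant multiples of $\sigma(X)$ and
$\sigma(X)\sqrt{\log d}$. The norm of $\Xf$, on the other hand, lies between
$\sigma(X)$ and $2\sigma(X)$, and is given exactly by a formula of Lehner
\cite{Leh99}. Building on ideas of Tropp \cite{Tro18}, Bandeira, Boedihardjo
and van Handel \cite{BBvH23} proved that
\begin{equation}
\label{eq:bbvh}
 \EE\|X\|\le\|\Xf\|+C\sigma(X)^{\frac12}v(X)^{\frac12}(\log d)^{\frac34}.
\end{equation}
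Their main theorem states, more generally, that the spectrum of $X$ lies with
high probability in a neighborhood of the spectrum of $\Xf$ whose radius is the
error term in \eqref{eq:bbvh}. The reverse inclusion, with the same radius, was
obtained by Bandeira, Cipolloni, Schr\"oder and van Handel \cite{BCSvH24}.

\subsection{The size of the error}

The error in \eqref{eq:bbvh} grows with $\sigma(X)$, and its power of the
logarithm is larger than the one known for matrices with independent entries
\cite{BvH16}. It was asked in \cite[\S8.2.1]{BBvH23} whether both defects can be
removed, that is, whether
\begin{equation}
\label{eq:question}
 \EE\|X\|\le\|\Xf\|+Cv(X)\sqrt{\log d}.
\end{equation}
To our knowledge, the best result in this direction is due to Bandeira,
Kunisky, Nizi\'c-Nikolac, Pesenti and Wang \cite{BKNPW26}. By realizing $X$ as
an operator on Fock space, they showed for $A_0=0$ that
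$\EE\|X\|\le2\sigma(X)+6\kappa(X)\sqrt{\log d}$ with a parameter
$\kappa(X)\le v(X)$, and that
\begin{equation}
\label{eq:bknpw}
 \EE\|X\|\le\|\Xf\|+C\big\{v(X)\sqrt{\log d}
 +\sigma(X)^{\frac13}v(X)^{\frac23}(\log d)^{\frac13}\big\}.
\end{equation}
This identifies $v(X)\sqrt{\log d}\ll\sigma(X)$ as the regime in which the free
model bounds the norm to leading order. Throughout that regime, however, the
last term of \eqref{eq:bknpw} dominates the error proposed in
\eqref{eq:question}.

\subsection{Overview of main results}

We prove \eqref{eq:question}, together with the matching lower bound and the
corresponding statement for the whole spectrum. Denote the Hausdorff distance
by $\mathrm{d_H}$.

\begin{thm}
\label{thm:intro}
There is a universal constant $C$ such that every model \eqref{eq:model}
satisfies
\[
 \big|\EE\|X\|-\|\Xf\|\big|\le
 \EE\,\mathrm{d_H}\big(\spc(X),\spc(\Xf)\big)\le Cv(X)\sqrt{\log d}.
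\]
\end{thm}

The order of the error cannot be improved, even for centered matrices with
$\sigma(X)\gg v(X)\sqrt{\log d}$ (Section \ref{sec:optimal}). The results of
Section \ref{sec:main} go further in several ways.
\begin{itemize}
\item Eigenvalues are located with multiplicity. For all $k$ simultaneously,
the $k$th eigenvalue of $X$ is within $Cv(X)\sqrt{\log d}$ of every quantile of
$\Xf$ between the levels $\frac{k-1}{d}$ and $\frac kd$.
\item The parameter $v(X)$ may be replaced by a parameter
$\chi(X)\le\min\{v(X),\sigma(X)\}$. Our error is therefore never larger, up to a
constant, than those in \eqref{eq:bbvh} and \eqref{eq:bknpw}.
\item Strong asymptotic freeness holds when $v=o((\log d)^{-1/2})$. The
condition in \cite{BBvH23} is $v=o((\log d)^{-3/2})$.
\end{itemize}
Bounds on the distance of eigenvalues from quantiles are called rigidity
estimates. Under mean-field and decay assumptions on the covariance, they are
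known on much finer scales \cite{AEK19,AEKS20}. Here nothing is assumed about the
covariance.

\subsection{Overview of the proofs}

\subsubsection{An exact equation}

Let $\Ng(u,H)$ be the expected number of positive eigenvalues of
$H+\sqrt u\sum_ig_iA_i$, and let $N(u,H)$ be the analogous quantity for the free
model. For this informal discussion we ignore questions of smoothness. The
Gaussian counting function solves the heat equation
\[
 \partial_u\Ng=\frac12\sum_i\partial_{A_i}^2\Ng.
\]
Our main observation is that the free counting function solves an equation of
the same type, with no remainder:
\begin{equation}
\label{eq:informal}
 \partial_uN=\frac12\sum_i\big\{\partial^2_{A_i-\re W_i}N
 +\partial^2_{\im W_i}N\big\},\qquad
 W_i=u\sum_jA_jGA_iGA_j.
\end{equation}
Here $G$ is the matrix-valued Stieltjes transform of the free model. Thus the
whole difference between the two models is a change in the directions of
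diffusion. In \eqref{eq:informal} the unstable second derivatives of $N$ never
need to be estimated; we only need to know that the matrices $W_i$ are small.

\subsubsection{A maximum principle}

The estimate we can prove for $W_i$ is a weighted one. After adding a scalar
semicircular variable of size $v(X)$ to the free model, we will show that
\[
 \sum_i\Tr[\rho\,W_i^*W_i]\lesssim v(X)^2\Tr\rho,\qquad\quad \rho=\nabla_HN.
\]
The parameter $\sigma(X)$ is absent because the Dyson equation for $G$ absorbs
it exactly, provided that the weight is $\rho$. To make this weight appear, we
compare $\Ng(u,H+M)$ with $N(u,H)+\Tr e^{\theta M}$ for all matrices $H,M$ at
once. At a point where the comparison is closest to failing, the gradient of
the penalty $\Tr e^{\theta M}$ must equal $\rho$. The Hessian of the penalty is
then controlled by precisely the weighted norm that we can bound.

\subsubsection{From counting functions to eigenvalues}

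The resulting inequality between distribution functions gives
\eqref{eq:question} at once. To locate every eigenvalue from both sides, we also
use that each gap of $\spc(\Xf)$ splits the mass into multiples of $\frac1d$,
and that each point of $\spc(\Xf)$ has mass at least $d^{-O(1)}$ nearby.

\begin{rem}
Several ingredients come from earlier work. The direct interpolation between
$X$ and $\Xf$ through the operators $H+\sqrt u\sum_iA_i\otimes s_i$ was used by
Wang, Lau and Zhou \cite{WLZ26}. Kathuria \cite{Kat26} combines free
interpolation with a regularized form of Lehner's formula in matrix
discrepancy problems. The block matrix that defines $\chi(X)$, and its bounds
by $v(X)$ and $\sigma(X)$, appear in \cite{BKNPW26}. Differentiating the Dyson
equation and taking its imaginary part are basic steps in \cite{AEK19}, and the
doubling of variables is borrowed from the theory of viscosity solutions
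\cite{CIL92}. The idea of deriving reverse bounds from ultracontractivity is due
to \cite{BCSvH24}.
\end{rem}

\subsection{Organization of this paper}

Section \ref{sec:main} states the results, and Section \ref{sec:ex} gives
examples that show their optimality. Background is collected in Section
\ref{sec:prelim}. The core of the argument is Section \ref{sec:dist}, which
compares the spectral distributions. Section \ref{sec:conc} deduces the bounds
on individual eigenvalues, and Section \ref{sec:saf} treats strong asymptotic
freeness. Section \ref{sec:disc} lists some questions that remain open.

\subsection{Notation}

We assume $d\ge2$. The letters $C,c$ denote positive universal constants, and
$a\lesssim b$ means $a\le Cb$. We write $\Tr$ and $\tr$ for the unnormalized
and normalized traces, $\|\cdot\|_{\HS}$ for the Hilbert--Schmidt norm, and
$\re B=\frac12(B+B^*)$, $\im B=\frac1{2\ii}(B-B^*)$. The eigenvalues of
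$H\in\Msa$ are $\lambda_1(H)\le\cdots\le\lambda_d(H)$. Scalars are identified
with multiples of the identity, and a matrix $B$ with $B\otimes\id$. For a
function $f$ on $\Msa$, we denote by $\partial_Bf(H)$ and $\partial_B^2f(H)$ the
first two derivatives of $s\mapsto f(H+sB)$ at $s=0$. The direction $B$ is held
fixed in this definition, even when it was chosen depending on $H$.

\section{Main results}
\label{sec:main}

\subsection{Concentration of the spectrum}

Let $X$ and $\Xf$ be as in \eqref{eq:model}. In addition to $\sigma(X)$, we use
the parameters
\begin{gather*}
 \sigma_*(X)=\sup_{z\in\mathbb C^n,\,\|z\|=1}\Big\|\sum_{i=1}^nz_iA_i\Big\|,
 \qquad
 v(X)=\sup_{z\in\mathbb C^n,\,\|z\|=1}\Big\|\sum_{i=1}^nz_iA_i\Big\|_{\HS},\\
 \chi(X)^2=\sup_{B\in\M_d(\mathbb C),\,\|B\|\le1}
 \Big\|\sum_{i,j=1}^ne_ie_j^*\otimes A_jBA_i\Big\|.
\end{gather*}
The first two agree with the parameters of the same name in \cite{BBvH23}. We
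recall in Lemma \ref{lem:param} that
\[
 \sigma_*(X)\le\chi(X)\le\min\{v(X),\sigma(X)\},
\]
so $\chi(X)$ may be replaced by $v(X)$ in every bound below.

Let $\mu_X=\frac1d\sum_k\delta_{\lambda_k(X)}$, and let $\muf$ be the spectral
distribution of $\Xf$. Their distribution functions are
$F_X(x)=\mu_X((-\infty,x])$ and $\Ff(x)=\muf((-\infty,x])$. For $1\le k\le d$,
define
\[
 \gamma_k^-=\sup\big\{x:\Ff(x)\le\tfrac{k-1}d\big\},\qquad
 \gamma_k^+=\inf\big\{x:\Ff(x)\ge\tfrac kd\big\}.
\]
These are the infimum and supremum of the quantile function of $\muf$ on the
interval $(\frac{k-1}d,\frac kd)$. The quantity we study is
\[
 \Delta(X)=\max_{1\le k\le d}
 \max\big\{|\lambda_k(X)-\gamma_k^-|,\,|\lambda_k(X)-\gamma_k^+|\big\}.
\]
It is the largest displacement in the monotone coupling of $\mu_X$ and $\muf$,
that is, their $\infty$-Wasserstein distance. The following is our main result.

\begin{thm}
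\label{thm:main}
Every model \eqref{eq:model} satisfies $\EE\Delta(X)\le C\chi(X)\sqrt{\log d}$
and
\[
 \PP\big[\Delta(X)>C\chi(X)\sqrt{\log d}+\sigma_*(X)t\big]\le e^{-t^2/2}
 \qquad\text{for all }t\ge0,
\]
where $C$ is a universal constant.
\end{thm}

The points $\gamma_k^\pm$ belong to the support $\spc(\Xf)$ of $\muf$, and the
intervals $[\gamma_k^-,\gamma_k^+]$ cover it. Hence
\[
 \big|\|X\|-\|\Xf\|\big|\le\mathrm{d_H}\big(\spc(X),\spc(\Xf)\big)\le\Delta(X),
\]
and Theorem \ref{thm:intro} follows. Moreover, $F_X(x)=\Ff(x)$ whenever $x$ is at
distance greater than $\Delta(X)$ from $\spc(\Xf)$. The free model therefore
predicts the exact number of eigenvalues on either side of each sufficiently
wide gap.

The definitions of $X$, $\Xf$ and $v(X)$ also make sense for rectangular
coefficients. We record the consequence for the extreme singular values, where
$\mathrm{s_{min}}(X)=\inf\spc((X^*X)^{1/2})$.

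\begin{cor}
\label{cor:rect}
Let $A_0,\ldots,A_n$ be complex $d_1\times d_2$ matrices with $d_1\ge d_2$. Then
\[
 \EE\big|\|X\|-\|\Xf\|\big|+
 \EE\big|\mathrm{s_{min}}(X)-\mathrm{s_{min}}(\Xf)\big|
 \le Cv(X)\sqrt{\log(d_1+d_2)}.
\]
\end{cor}

Theorem \ref{thm:main} and Corollary \ref{cor:rect} are proved in Section
\ref{sec:conc}.

\subsection{The spectral distribution}

Theorem \ref{thm:main} rests on the following comparison, which is proved in
Section \ref{sec:dist}. It involves neither $d$ nor $\sigma(X)$.

\begin{thm}
\label{thm:dist}
For every model \eqref{eq:model}, every $x\in\mathbb R$ and every $t\ge0$,
\[
 \Ff(x-\delta)-e^{-t^2/2}\le\EE F_X(x)\le\Ff(x+\delta)+e^{-t^2/2},
 \qquad \delta=(4+2t)\chi(X).
\]
\end{thm}

In particular, the expected number of eigenvalues of $X$ with absolute value
greater than $\|\Xf\|+(4+2t)\chi(X)$ is at most $2de^{-t^2/2}$. Integrating this
tail bound over $t\ge\sqrt{2\log2d}$ gives \eqref{eq:question} with explicit
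constants:
\begin{equation}
\label{eq:explicit}
 \EE\|X\|\le\|\Xf\|+\chi(X)\big(\sqrt{8\log2d}+6\big).
\end{equation}

\subsection{Strong asymptotic freeness}

The next result lowers the exponent $\frac32$ in \cite[Theorem 2.10]{BBvH23} to
$\frac12$. It is proved in Section \ref{sec:saf}.

\begin{thm}
\label{thm:saf}
For each $N$, let $H^N=(H_1^N,\ldots,H_m^N)$ consist of independent self-adjoint
matrices of dimension $d=d(N)\ge N$, each with jointly Gaussian entries. Suppose
that for each $k$, as $N\to\infty$,
\[
 \|\EE H_k^N\|\to0,\qquad\|\EE[(H_k^N)^2]-\id\|\to0,\qquad
 v(H_k^N)\sqrt{\log d}\to0.
\]
Let $s=(s_1,\ldots,s_m)$ be a free semicircular family. Then for every
noncommutative polynomial $p$,
\[
 \tr p(H^N)\to\tau(p(s))\qquad\text{and}\qquad\|p(H^N)\|\to\|p(s)\|
\]
almost surely and in $L^1$.
\end{thm}

\section{Examples}
\label{sec:ex}

\subsection{Independent entries}

Let $X$ be real symmetric with entries $X_{ij}=a_{ij}+b_{ij}g_{ij}$, where
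$(g_{ij})_{i\ge j}$ are i.i.d.\ standard Gaussians. The coefficients in
\eqref{eq:model} are then orthogonal, so $v(X)\le\sqrt2\max_{ij}|b_{ij}|$ and
\[
 \EE\Delta(X)\lesssim\max_{ij}|b_{ij}|\sqrt{\log d}.
\]
Thus the error term of the norm bound in \cite{BvH16} controls every eigenvalue
from both sides, for any mean and any variance profile.

\begin{example}[Sparse Wigner matrices]
Fix an $r$-regular graph on $d$ vertices. Let $a_{ij}=0$, and let
$b_{ij}=r^{-1/2}$ on the edges and $b_{ij}=0$ elsewhere. Then $\EE X^2=\id$, so
$\muf$ is the semicircle law \cite[Lemma 7.9]{BBvH23}. Whatever the graph, all
eigenvalues are with high probability within $C\sqrt{(\log d)/r}$ of the
semicircle quantiles. Independent copies of $X$ are strongly asymptotically free
as soon as $r/\log d\to\infty$.

Now take $r=\lceil\frac14\log d\rceil$. Then $v(X)\sqrt{\log d}$ is bounded, but
the largest entry of $X$ tends to $\sqrt8>2$ in probability. Hence
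$\|X\|\not\to2$, and the last assumption of Theorem \ref{thm:saf} cannot be
weakened to boundedness.
\end{example}

\subsection{Optimality}
\label{sec:optimal}

Diagonal matrices show that the error in Theorem \ref{thm:intro} is needed when
$\sigma(X)=v(X)$. The following example shows that a large ratio
$\sigma(X)/v(X)$ does not help.

\begin{lem}
Let $m\ge2$ and $L\ge3$, and let $\xi_1,\ldots,\xi_L$ be independent standard
Gaussian vectors in $\mathbb R^m$. The matrix
\[
 X=\bigoplus_{l=1}^L\begin{bmatrix}0&\xi_l^*\\ \xi_l&0\end{bmatrix}
\]
of dimension $d=L(m+1)$ satisfies $\sigma(X)=\sqrt m$, $v(X)=\sqrt2$, and
\[
 \EE\|X\|\ge\|\Xf\|+\sqrt{\log L}-C.
\]
\end{lem}

\begin{proof}
The parameters are computed directly, and \eqref{eq:pisier} below gives
$\|\Xf\|\le\sqrt m+1$. The density $f(r)\propto r^{m-1}e^{-r^2/2}$ of $\|\xi_1\|$
is maximal at $r_0=\sqrt{m-1}$. We have $(\log f)''\le-1$ everywhere, so
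$f(r_0)\ge(2\pi)^{-1/2}$. We also have $(\log f)''\ge-2$ on $[r_0,\infty)$, so
$f(r_0+s)\ge(2\pi)^{-1/2}e^{-s^2}$ for $s\ge0$. Therefore
\[
 \PP\big[\|\xi_1\|\ge r_0+\sqrt{\log L}-1\big]\ge(2\pi)^{-1/2}L^{-1}.
\]
It follows that $\|X\|=\max_l\|\xi_l\|$ exceeds $r_0+\sqrt{\log L}-1$ with
probability at least $c$. As $\|X\|$ is a $1$-Lipschitz function of
$(\xi_l)_{l\le L}$, Gaussian concentration completes the proof.
\end{proof}

For $L>m$ we have $\log L\ge\frac12\log d$. The error $v(X)\sqrt{\log d}$ is thus
attained up to a constant, for large $d$, with $\sigma(X)/v(X)$ of any order
between $1$ and $d^{1/4}$.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Free probability}

We refer to \cite{NS06,MS17} for background. Semicircular families are taken in
a unital $C^*$-algebra with a faithful tracial state $\tau$, and are normalized
so that $\tau(s_i^2)=1$ and $\|s_i\|=2$. The measure $\muf$ is defined by
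$\int f\,d\muf=({\tr}\otimes\tau)f(\Xf)$. By faithfulness, its support is
$\spc(\Xf)$. We will use three known facts.

The first is the free Khintchine inequality \cite[\S9.9]{Pis03}: for matrices
$A_i$ of any common size,
\begin{equation}
\label{eq:pisier}
 \Big\|\sum_iA_i\otimes s_i\Big\|\le
 \Big\|\sum_iA_i^*A_i\Big\|^{\frac12}+\Big\|\sum_iA_iA_i^*\Big\|^{\frac12}.
\end{equation}

The second is the matrix Dyson equation \cite{Leh99,HT05,MS17}. For any model
\eqref{eq:model} and any $z\in\mathbb C$ with $\im z>0$, the matrix
$G=(\mathrm{id}\otimes\tau)[(z-\Xf)^{-1}]$ is invertible and satisfies
\begin{equation}
\label{eq:mde}
 G^{-1}=z-A_0-S(G),\qquad\text{where }S(B):=\sum_{i=1}^nA_iBA_i.
\end{equation}

The third is Bo\.zejko's form of the Haagerup inequality \cite{Boz91}; see also
\cite[Theorem 5.3.4]{BS98}. Write $\|P\|_2=\tau(P^*P)^{1/2}$. If a polynomial $P$
of degree $l$ in $s_1,\ldots,s_n$ is orthogonal to all polynomials of lower
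degree, then $\|P\|\le(l+1)\|P\|_2$. By orthogonal decomposition and
Cauchy--Schwarz,
\begin{equation}
\label{eq:bozejko}
 \|P\|\le(m+1)^{\frac32}\|P\|_2\qquad
 \text{for every polynomial $P$ of degree at most }m.
\end{equation}

\subsection{Matrix parameters}

The upper bounds on $\chi(X)$ in the next lemma are those of
\cite[Proposition 1.3 and Lemma 4.7]{BKNPW26}, where $B$ is positive definite.
We need general $B$, and include the proof.

\begin{lem}
\label{lem:param}
We have $d^{-1/2}\sigma(X)\le\sigma_*(X)\le\chi(X)\le\min\{v(X),\sigma(X)\}$.
\end{lem}

\begin{proof}
For a unit vector $x$ we have
$\sum_i\|A_ix\|^2=\sum_{a=1}^d\sum_i|\langle e_a,A_ix\rangle|^2\le d\sigma_*(X)^2$,
which is the first inequality. For a unit vector $z\in\mathbb C^n$ and
$A=\sum_iz_iA_i$, the compression of $\sum_{ij}e_ie_j^*\otimes A_jA_i$ to
$z\otimes\mathbb C^d$ is $AA^*$. This gives the second.

For the last inequality, let $\|B\|\le1$, and let $x_i,y_i\in\mathbb C^d$ satisfy
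$\sum_i\|x_i\|^2=\sum_i\|y_i\|^2=1$. We must bound
$I=\sum_{ij}\langle A_jy_i,BA_ix_j\rangle$. Cauchy--Schwarz gives
$|I|\le\sigma(X)^2$. Next, define $P_b=\sum_j\overline{x_j(b)}A_j$ and
$Q_a=\sum_i\overline{y_i(a)}A_i$. Expanding $x_j$ and $y_i$ in coordinates yields
\[
 |I|=\Big|\sum_{a,b=1}^d\langle P_be_a,BQ_ae_b\rangle\Big|
 \le\Big(\sum_b\|P_b\|_{\HS}^2\Big)^{\frac12}
 \Big(\sum_a\|Q_a\|_{\HS}^2\Big)^{\frac12}\le v(X)^2.\qedhere
\]
\end{proof}

Applying the definition of $\chi(X)$ to one column at a time, we obtain
\begin{equation}
\label{eq:crossing}
 \sum_i\Big\|\sum_jA_jBA_iZ_j\Big\|_{\HS}^2\le
 \chi(X)^4\|B\|^2\sum_j\|Z_j\|_{\HS}^2
\end{equation}
for all $B,Z_1,\ldots,Z_n\in\M_d(\mathbb C)$. This is the form in which the
parameter will be used.

\subsection{Gaussian and matrix analysis}

If $f:\Msa\to\mathbb R$ is $1$-Lipschitz for the operator norm, Gaussian
concentration gives \cite[Corollary 4.14]{BBvH23}
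\begin{equation}
\label{eq:conc}
 \PP[f(X)>\EE f(X)+\sigma_*(X)t]\le e^{-t^2/2}\qquad\text{for all }t\ge0.
\end{equation}
We also need two elementary properties of the trace exponential.

\begin{lem}
\label{lem:exp}
Let $H,M,B\in\Msa$ and $\theta>0$, and let $h:\mathbb R\to[0,1]$ be
nondecreasing. Then
\[
 \partial_B^2\Tr e^{\theta M}\le\theta^2\Tr[e^{\theta M}B^2],\qquad\quad
 \Tr h(H+M)\le\Tr h(H)+\Tr e^{\theta M}.
\]
\end{lem}

\begin{proof}
In a basis where $M$ is diagonal with entries $m_a$, the second derivative is
\[
 \theta^2\sum_{a,b}|B_{ab}|^2\int_0^1e^{\theta(sm_a+(1-s)m_b)}\,ds.
\]
By convexity, the integral is at most $\frac12(e^{\theta m_a}+e^{\theta m_b})$.
This proves the first claim. For the second, let $r\le\Tr e^{\theta M}$ be the
number of positive eigenvalues of $M$. Weyl's inequality gives
$\lambda_k(H+M)\le\lambda_{k+r}(H)$ for $k\le d-r$. Hence
$\Tr h(H+M)\le\Tr h(H)+r$.
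\end{proof}

\section{The spectral distribution}
\label{sec:dist}

This section proves Theorem \ref{thm:dist}. If $\chi(X)=0$, then $X=A_0$ by Lemma
\ref{lem:param} and there is nothing to prove. By scaling, we may therefore
assume throughout the section that
\[
 \chi(X)=1.
\]

\subsection{The basic construction}

Fix $\eta>0$. We count positive eigenvalues by means of the smoothed step
function
\[
 h(x)=\frac1\pi\im\log(\ii\eta-x)=\frac12+\frac1\pi\arctan\frac x\eta,
\]
where $\log$ is the principal branch. Let $s_0,s_1,\ldots,s_n$ be a free
semicircular family. For $u\in[0,1]$ and $H\in\Msa$, set
\[
 Y=H+\sqrt u\,\Big(\id\otimes s_0+\sum_{i=1}^nA_i\otimes s_i\Big).
\]
The extra variable $s_0$ moves the spectrum by at most $2$. It serves to keep the
Stieltjes transform bounded as $\eta\to0$. The free and Gaussian counting
functions are
\[
 N(u,H)=({\Tr}\otimes\tau)\,h(Y),\qquad\quad
 \Ng(u,H)=\EE\Tr h\Big(H+\sqrt u\sum_{i=1}^ng_iA_i\Big).
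\]
Both take values in $[0,d]$, are continuous, are smooth for $u>0$, and equal
$\Tr h(H)$ at $u=0$. As $H\mapsto\Tr h(H)$ has bounded derivatives of all orders,
Gaussian integration by parts gives
\begin{equation}
\label{eq:heat}
 \partial_u\Ng=\frac12\sum_{i=1}^n\partial_{A_i}^2\Ng.
\end{equation}

To each point $(u,H)$ with $u>0$ we associate
\[
 R=(\ii\eta-Y)^{-1},\qquad G=(\mathrm{id}\otimes\tau)[R],\qquad
 \rho=-\frac1\pi\im G.
\]
The matrix $\rho=\frac\eta\pi(\mathrm{id}\otimes\tau)[RR^*]$ is positive definite.
The Dyson equation \eqref{eq:mde} for $Y$ reads
\begin{equation}
\label{eq:mde2}
 G^{-1}+uT(G)=\ii\eta-H,\qquad\text{where }T(B):=B+S(B).
\end{equation}
Finally, for $1\le i\le n$ we define
\[
 W_i=uT(GA_iG),\qquad U_i=\re W_i,\qquad V_i=\im W_i.
\]

\subsection{An equation for the free counting function}

The following is the precise form of \eqref{eq:informal}. The last term accounts
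for $s_0$, which has no Gaussian counterpart.

\begin{prop}
\label{prop:pde}
For $u>0$ we have $\partial_BN=\Tr[\rho B]$ for all $B\in\Msa$, and
\[
 \partial_uN=\frac12\sum_{i=1}^n
 \big\{\partial^2_{A_i-U_i}N+\partial^2_{V_i}N\big\}+\Tr[\rho\re G].
\]
\end{prop}

\begin{proof}
For $B,B'\in\M_d(\mathbb C)$, define
\[
 \mathcal R(B)=(\mathrm{id}\otimes\tau)[RBR],\qquad
 q(B,B')=\Tr[\mathcal R(B)B']=({\Tr}\otimes\tau)[RBRB'].
\]
The form $q$ is complex bilinear, and it is symmetric because $\tau$ is tracial.
The derivative of $({\Tr}\otimes\tau)\log(\ii\eta-Y)$ along a variation $\dot Y$
is $-({\Tr}\otimes\tau)[R\dot Y]$, and the derivative of $R$ is $R\dot YR$. Thus
for self-adjoint $B$,
\begin{equation}
\label{eq:derivs}
 \partial_BN=\Tr[\rho B],\qquad\partial_BG=\mathcal R(B),\qquad
 \partial_B^2N=-\frac1\pi\im q(B,B).
\end{equation}
Next, $\partial_uY=(Y-H)/2u$, and \eqref{eq:mde2} gives
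\[
 (\mathrm{id}\otimes\tau)[(Y-H)R]=(\ii\eta-H)G-\id=uT(G)G.
\]
Since $\im\Tr G^2=-2\pi\Tr[\rho\re G]$, we obtain
\begin{equation}
\label{eq:time}
 \partial_uN=-\frac1{2\pi}\im\Tr[T(G)G]
 =-\frac1{2\pi}\sum_{i=1}^n\im\Tr[A_iGA_iG]+\Tr[\rho\re G].
\end{equation}

Differentiating \eqref{eq:mde2} in a self-adjoint direction $B$ shows that
\[
 \mathcal D(\mathcal R(B))=B,\qquad\text{where }
 \mathcal D(Z):=G^{-1}ZG^{-1}-uT(Z).
\]
Both maps are complex linear, so this holds for all $B\in\M_d(\mathbb C)$. As the
dimension is finite, $\mathcal R=\mathcal D^{-1}$. Put $Z_i=GA_iG$. Then
$\mathcal D(Z_i)=A_i-W_i$, and hence $\mathcal R(A_i-W_i)=Z_i$. By the symmetry of
$q$,
\begin{align*}
 q(A_i-U_i,A_i-U_i)+q(V_i,V_i)
 &=q(A_i-W_i,A_i-W_i^*)\\
 &=\Tr[Z_iA_i]-u\Tr[Z_iT(Z_i^*)].
\end{align*}
The last trace equals $\Tr[Z_iZ_i^*]+\sum_j\Tr[Z_iA_jZ_i^*A_j]$, and each of these
terms is real. Taking imaginary parts and using \eqref{eq:derivs}, we find
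\[
 \partial^2_{A_i-U_i}N+\partial^2_{V_i}N=-\frac1\pi\im\Tr[A_iGA_iG].
\]
Substituting this into \eqref{eq:time} completes the proof.
\end{proof}

We now bound the matrices $U_i,V_i$ with respect to the weight $\rho$.

\begin{lem}
\label{lem:ward}
For $u>0$ we have $\|G\|\le u^{-1/2}$, $\|W_i\|\le(1+\sigma(X)^2)\|A_i\|$, and
\[
 \sum_{i=1}^n\Tr[\rho(U_i^2+V_i^2)]\le4\Tr\rho.
\]
\end{lem}

\begin{proof}
By \eqref{eq:mde2}, $\im(G^{-1})=\eta+\pi uT(\rho)$. For any invertible matrix,
$-\im G=G\im(G^{-1})G^*=G^*\im(G^{-1})G$. Therefore
\begin{equation}
\label{eq:ward}
 \rho\ge uG\rho G^*+uGS(\rho)G^*,\qquad\quad
 \rho\ge uG^*\rho G+uG^*S(\rho)G.
\end{equation}
All terms here are positive semidefinite. In particular
$\rho\ge uG\rho G^*\ge u^2GG^*\rho\,GG^*$. Evaluating this on a top eigenvector of
$GG^*$ and using $\rho>0$ gives $u\|G\|^2\le1$. The bound on $\|W_i\|$ follows,
as $\|T(B)\|\le(1+\sigma(X)^2)\|B\|$.

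Write $W_i=W_i'+W_i''$ with $W_i'=uGA_iG$ and $W_i''=uS(GA_iG)$. Two applications
of the first inequality in \eqref{eq:ward} yield
\[
 \sum_i\|W_i'\rho^{\frac12}\|_{\HS}^2
 =u\Tr[G\,S(uG\rho G^*)\,G^*]\le u\Tr[GS(\rho)G^*]\le\Tr\rho.
\]
For the other part, apply \eqref{eq:crossing} with $B=G$ and
$Z_j=GA_j\rho^{1/2}$. Since $\chi(X)=1$,
\[
 \sum_i\|W_i''\rho^{\frac12}\|_{\HS}^2
 \le u\|G\|^2\cdot u\Tr[GS(\rho)G^*]\le\Tr\rho.
\]
The triangle inequality gives $\sum_i\Tr[\rho W_i^*W_i]\le4\Tr\rho$. As
$W_i^*=uT(G^*A_iG^*)$, the same argument with the second inequality in
\eqref{eq:ward} gives $\sum_i\Tr[\rho W_iW_i^*]\le4\Tr\rho$. We conclude using
$U_i^2+V_i^2=\frac12(W_i^*W_i+W_iW_i^*)$.
\end{proof}

\subsection{The maximum principle}

We can now compare the two counting functions.

\begin{prop}
\label{prop:compare}
Let $\theta>0$ and $b(u)=2\theta u+2\sqrt u$. For all $u\in[0,1]$ and
$H,M\in\Msa$,
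\[
 \Ng(u,H+M)\le N(u,H+b(u))+\Tr e^{\theta M}.
\]
\end{prop}

\begin{proof}
Define
\[
 \Psi(u,H,M)=N(u,H+b(u))+\Tr e^{\theta M}-\Ng(u,H+M).
\]
Then $\Psi\ge-d$ everywhere, and $\Psi\ge0$ when $u=0$ by Lemma \ref{lem:exp}.
Suppose that $\Psi$ takes a negative value. We can then fix $\beta>0$ such that
\[
 \Psi_\varepsilon(u,H,M)=\Psi(u,H,M)+\beta u
 +\varepsilon\big(\|H\|_{\HS}^2+\|M\|_{\HS}^2\big)
\]
takes a negative value for all sufficiently small $\varepsilon>0$. This function
is continuous and coercive, so it attains its minimum at some point $(u,H,M)$. As
the minimum is negative,
\[
 u>0,\qquad\quad\varepsilon\big(\|H\|_{\HS}^2+\|M\|_{\HS}^2\big)\le d.
\]
From now on, $G,\rho,U_i,V_i$ and the partial derivatives of $N$ are evaluated at
$(u,H+b(u))$, and those of $\Ng$ at $(u,H+M)$. The constants in $O(\cdot)$ may
depend on $d,\theta,A_1,\ldots,A_n$, but not on $\varepsilon$ or on the minimizer.
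By Lemma \ref{lem:ward}, $U_i$ and $V_i$ are $O(1)$.

The first derivative of $\Psi_\varepsilon$ with respect to $(H,M)$ vanishes in each
direction $(B,-B)$. This means that
\[
 \theta e^{\theta M}=\rho+2\varepsilon(H-M)=\rho+O(\sqrt\varepsilon).
\]
Lemmas \ref{lem:exp} and \ref{lem:ward} therefore give
\begin{equation}
\label{eq:penalty}
 \frac12\sum_i(\partial_{U_i}^2+\partial_{V_i}^2)\Tr e^{\theta M}
 \le\frac{\theta^2}2\sum_i\Tr[e^{\theta M}(U_i^2+V_i^2)]
 \le2\theta\Tr\rho+O(\sqrt\varepsilon).
\end{equation}

The second derivative of $\Psi_\varepsilon$ with respect to $(H,M)$ is nonnegative
in each of the directions
\[
 (A_i-U_i,\,U_i)\qquad\text{and}\qquad(V_i,\,-V_i),\qquad 1\le i\le n.
\]
In the first direction $H+M$ moves by $A_i$, and in the second it does not move.
Adding these $2n$ inequalities and dividing by two gives
\begin{multline*}
 0\le\frac12\sum_i\big\{\partial^2_{A_i-U_i}N+\partial^2_{V_i}N\big\}
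 -\frac12\sum_i\partial^2_{A_i}\Ng\\
 +\frac12\sum_i(\partial_{U_i}^2+\partial_{V_i}^2)\Tr e^{\theta M}+O(\varepsilon).
\end{multline*}
We insert Proposition \ref{prop:pde}, \eqref{eq:heat} and \eqref{eq:penalty}, and
use the bound $|{\Tr}[\rho\re G]|\le u^{-1/2}\Tr\rho$ from Lemma \ref{lem:ward}.
The result is
\[
 0\le\partial_uN-\partial_u\Ng+(2\theta+u^{-1/2})\Tr\rho+O(\sqrt\varepsilon).
\]
Since $b'(u)=2\theta+u^{-1/2}$ and $\partial_{\id}N=\Tr\rho$, this says that
\[
 0\le\partial_u\Psi+O(\sqrt\varepsilon)
 =\partial_u\Psi_\varepsilon-\beta+O(\sqrt\varepsilon).
\]
But $\partial_u\Psi_\varepsilon\le0$ at a minimizer with $0<u\le1$. Thus
$\beta\le O(\sqrt\varepsilon)$, which is false for small $\varepsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:dist}}

It remains to choose $M$ and to remove the smoothing.

\begin{proof}[Proof of Theorem \ref{thm:dist}]
We may assume $t>0$. Apply Proposition \ref{prop:compare} with $u=1$,
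$\theta=t/2$, $M=-t$ and $H=A_0-x+t$. As $b(1)=t+2$, we obtain
\[
 \EE\tr h(X-x)\le({\tr}\otimes\tau)\,h(\Xf+\id\otimes s_0-x+2t+2)+e^{-t^2/2}.
\]
The map $Y\mapsto({\tr}\otimes\tau)h(Y)$ is monotone on self-adjoint operators,
because its derivative along $\dot Y\ge0$ is
$({\tr}\otimes\tau)[h'(Y)\dot Y]\ge0$. Using $s_0\le2$ and $\delta=4+2t$, we get
\[
 \EE\int h(y-x)\,\mu_X(dy)\le\int h(y-x+\delta)\,\muf(dy)+e^{-t^2/2}.
\]
As $\eta\downarrow0$, the function $h$ converges pointwise to
$1_{(0,\infty)}+\frac121_{\{0\}}$. Hence for every $x$,
\begin{equation}
\label{eq:tails}
 \EE\mu_X((x,\infty))\le\muf([x-\delta,\infty))+e^{-t^2/2}.
\end{equation}
Taking limits from the right in $x$ gives \eqref{eq:tails} with both intervals
open. This is the lower bound on $\EE F_X(x)$. Taking limits from the left gives
\eqref{eq:tails} with both intervals closed. Applied to the model $-X$ at the
point $-x$, this is the upper bound.
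\end{proof}

\section{Concentration of the spectrum}
\label{sec:conc}

Theorem \ref{thm:dist} has an additive error, so it cannot detect a part of
$\spc(\Xf)$ that carries very little mass. We first show that no such part exists
on the scale $\chi(X)$, and then prove Theorem \ref{thm:main}. In Sections
\ref{sec:mass} and \ref{sec:pfmain} we keep the normalization $\chi(X)=1$.

\subsection{The mass of the free spectrum}
\label{sec:mass}

The next lemma adapts the ultracontractive method of \cite{BCSvH24}. The estimate
does not depend on $A_0$.

\begin{lem}
\label{lem:mass}
There is a universal constant $c\in(0,1)$ such that
\[
 \muf((x-1,x+1))\ge cd^{-7}\qquad\text{for every }x\in\spc(\Xf).
\]
\end{lem}

\begin{proof}
Shifting $A_0$, we may assume $x=0$. Write $\Xf=A_0+Z$. By \eqref{eq:pisier} and
Lemma \ref{lem:param}, $\|Z\|\le2\sqrt d$. For an integer $K$ to be chosen, set
\[
 r=Kd,\qquad m=22Kd^2,\qquad f(y)=\Big(\frac{\sin2y}{2y}\Big)^r.
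\]
Then $f(0)=1$, $|f|\le1$, and $|f(y)|\le2^{-r}$ for $|y|\ge1$. Moreover,
$f(y)=\int e^{\ii ty}\,\nu(dt)$ for a probability measure $\nu$ on $[-2r,2r]$.

Iterating Duhamel's formula expands $e^{\ii t(A_0+Z)}$ in a series whose $l$th
term is an integral of products
$e^{\ii t_0A_0}Ze^{\ii t_1A_0}\cdots Ze^{\ii t_lA_0}$ over a simplex of volume
$|t|^l/l!$. The entries of this term are polynomials of degree at most $l$ in
$s_1,\ldots,s_n$. For $|t|\le2r$ and $l>m$, its norm is at most
\[
 \frac{(4r\sqrt d)^l}{l!}\le\Big(\frac{4er\sqrt d}{l}\Big)^l\le2^{-l}.
\]
Truncating the series and integrating against $\nu$, we obtain a $d\times d$
matrix $P$ of polynomials of degree at most $m$ with $\|f(\Xf)-P\|\le2^{-m}$.

Let $\|\cdot\|_2$ now denote the $L^2$ norm for ${\tr}\otimes\tau$. Applying
\eqref{eq:bozejko} to each entry of $P$ gives
\[
 \|P\|\le\Big(\sum_{a,b}\|P_{ab}\|^2\Big)^{\frac12}\le\Lambda\|P\|_2,\qquad
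 \Lambda:=(m+1)^{\frac32}\sqrt d\le(23K)^{\frac32}d^{\frac72}.
\]
Since $0\in\spc(\Xf)$ and $m\ge r$, it follows that
\[
 1\le\|f(\Xf)\|\le2^{-m}+\Lambda\big(\|f(\Xf)\|_2+2^{-m}\big)
 \le\Lambda\,\muf((-1,1))^{\frac12}+3\Lambda2^{-r}.
\]
Choose a universal $K$ so large that $3\Lambda2^{-Kd}\le\frac12$ for all $d\ge2$.
Then $\muf((-1,1))\ge(2\Lambda)^{-2}$.
\end{proof}

The following integrality property is known; see \cite{HST06,AEK20}. We give a
short proof for completeness.

\begin{lem}
\label{lem:integer}
If $x\in\mathbb R\setminus\spc(\Xf)$, then $d\,\Ff(x)$ is an integer.
\end{lem}

\begin{proof}
Let $G=G(z)$ be as in \eqref{eq:mde}. We claim that for $\im z>0$,
\[
 \exp\Big(d\int\log(z-y)\,\muf(dy)\Big)
 =\det\big(z-A_0-S(G)\big)\exp\Big(\frac12\Tr[GS(G)]\Big).
\]
The logarithmic derivative of the left side is $\Tr G$. By \eqref{eq:mde}, that of
the right side is $\Tr[G(\id-S(G'))]+\Tr[GS(G')]=\Tr G$. Both sides are asymptotic
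to $z^d$ as $z\to\ii\infty$, which proves the claim.

Now let $z\to x$. Then $G(z)$ converges to a self-adjoint matrix, so the right
side has a real limit. The left side converges to a nonzero number with argument
$\pi d(1-\Ff(x))$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{sec:pfmain}

Together, the two lemmas show that $\Ff$ falls below $\frac kd$ by a polynomial
amount just to the left of $\gamma_k^+$. This is enough room to apply Theorem
\ref{thm:dist}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\alpha=cd^{-7}$ be as in Lemma \ref{lem:mass}, and fix $k$. We claim that
\begin{equation}
\label{eq:room}
 \Ff(\gamma_k^+-3)\le\frac kd-\alpha.
\end{equation}
Put $x=\gamma_k^+-2$. By definition of $\gamma_k^+$, we have $\Ff(x+1)<\frac kd$.
If $x\in\spc(\Xf)$, Lemma \ref{lem:mass} gives $\Ff(x-1)\le\Ff(x+1)-\alpha$.
Otherwise, Lemma \ref{lem:integer} gives $\Ff(x-1)\le\Ff(x)\le\frac{k-1}d$. In both
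cases \eqref{eq:room} holds.

Choose $t\lesssim\sqrt{\log d}$ with $e^{-t^2/2}=\alpha/2$, and let
$y=\gamma_k^+-7-2t$. By Theorem \ref{thm:dist} and \eqref{eq:room},
\[
 \frac kd\,\PP[\lambda_k(X)\le y]\le\EE F_X(y)\le\frac kd-\frac\alpha2.
\]
Hence $\PP[\lambda_k(X)>y]\ge\alpha/2=e^{-t^2/2}$. The function $\lambda_k$ is
$1$-Lipschitz and $\sigma_*(X)\le1$, so \eqref{eq:conc} forces
$y\le\EE\lambda_k(X)+t$. We have shown that
\[
 \gamma_k^+\le\EE\lambda_k(X)+7+3t.
\]
Replacing $X$ by $-X$ and $k$ by $d+1-k$ turns $\lambda_k(X)$ into $-\lambda_k(X)$
and $\gamma_k^+$ into $-\gamma_k^-$. Thus also
$\gamma_k^-\ge\EE\lambda_k(X)-7-3t$. As $\gamma_k^-\le\gamma_k^+$, both quantiles
lie within $7+3t$ of $\EE\lambda_k(X)$. Therefore
\[
 \EE\Delta(X)\le7+3t+\EE\max_k|\lambda_k(X)-\EE\lambda_k(X)|\lesssim\sqrt{\log d},
\]
where the last step uses \eqref{eq:conc} and a union bound. Finally, with the
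numbers $\gamma_k^\pm$ held fixed, $\Delta$ is a $1$-Lipschitz function of the
matrix. The tail bound follows from \eqref{eq:conc}.
\end{proof}

\subsection{Proof of Corollary \ref{cor:rect}}

We use the usual self-adjoint dilation.

\begin{proof}[Proof of Corollary \ref{cor:rect}]
The matrix $\breve X=\big[\begin{smallmatrix}0&X\\X^*&0\end{smallmatrix}\big]$ is
a model \eqref{eq:model} of dimension $d=d_1+d_2$ with
$v(\breve X)\le\sqrt2\,v(X)$. Its free model is the dilation of $\Xf$, and
\[
 \lambda_d(\breve X)=\|X\|,\qquad\quad
 \lambda_{d_1+1}(\breve X)=\mathrm{s_{min}}(X).
\]
Let $\nu$ be the spectral distribution of $(\Xf^*\Xf)^{1/2}$, and let $\nu^-$ be
its reflection. Comparing moments and using that $\tau$ is tracial, we see that
the free model of $\breve X$ has spectral distribution
$\frac1d\{(d_1-d_2)\delta_0+d_2\nu+d_2\nu^-\}$. Its quantiles thus satisfy
$\gamma_d^+=\|\Xf\|$ and $\gamma_{d_1+1}^-=\mathrm{s_{min}}(\Xf)$. Now apply
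Theorem \ref{thm:main} to $\breve X$.
\end{proof}

\section{Strong asymptotic freeness}
\label{sec:saf}

We follow the route of \cite[\S7.2]{BBvH23}, with Theorem \ref{thm:main} as the
input. In the setting of Theorem \ref{thm:saf}, fix self-adjoint matrices
$B_0,\ldots,B_m$ of any common size, and define
\[
 \Xi^N=B_0\otimes\id+\sum_{k=1}^mB_k\otimes H_k^N,\qquad\quad
 \Xi=B_0\otimes\id+\sum_{k=1}^mB_k\otimes s_k.
\]

\begin{lem}
\label{lem:pencil}
Almost surely, $\mathrm{d_H}(\spc(\Xi^N),\spc(\Xi))\to0$ and
$\tr[(\Xi^N)^q]\to({\tr}\otimes\tau)[\Xi^q]$ for every $q\in\mathbb N$.
\end{lem}

\begin{proof}
By independence, $v(\Xi^N)^2\le\sum_k\|B_k\|_{\HS}^2\,v(H_k^N)^2=o(1/\log d)$.
Apply Theorem \ref{thm:main} with $t=2\sqrt{\log d}$. The failure probability
$d^{-2}\le N^{-2}$ is summable, so $\Delta(\Xi^N)\to0$ almost surely. It is
therefore enough to prove the two claims for $\Xi^N_{\rm free}$ in place of
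$\Xi^N$.

This is done as in \cite[Lemmas 7.9 and 7.10]{BBvH23}. Write
$H_k^N=\EE H_k^N+\sum_{i\ge1}g_{ki}D_{ki}$ and $\Sigma_k=\sum_iD_{ki}^2$, so that
$\|\Sigma_k-\id\|\to0$. For a free semicircular family $(s_{ki})_{k\le m,\,i\ge0}$
and large $N$, define
\[
 \tilde s_k=\|\Sigma_k\|^{-\frac12}\Big(\sum_{i\ge1}D_{ki}\otimes s_{ki}
 +(\|\Sigma_k\|-\Sigma_k)^{\frac12}\otimes s_{k0}\Big).
\]
The squares of the coefficients of $\tilde s_k$ sum to $\id$. Expand a joint
moment of the $\tilde s_k$ over noncrossing pairings and remove adjacent pairs one
at a time. This shows that $\tilde s_1,\ldots,\tilde s_m$ is a free semicircular
family for ${\tr}\otimes\tau$. Hence $B_0\otimes\id+\sum_kB_k\otimes\tilde s_k$
has the same spectral distribution and spectrum as $\Xi$. By \eqref{eq:pisier},
its distance in norm from $\Xi^N_{\rm free}$ tends to zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:saf}]
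The linearization theorem of Haagerup and Thorbj{\o}rnsen \cite{HT05}, in the form
\cite[Theorem 7.7]{BBvH23}, states the following. Suppose that for every choice
of $B_0,\ldots,B_m$ and every $\varepsilon>0$, almost surely
$\spc(\Xi^N)\subseteq\spc(\Xi)+[-\varepsilon,\varepsilon]$ for all large $N$. Then
$\limsup_N\|p(H^N)\|\le\|p(s)\|$ almost surely for every $p$. Lemma
\ref{lem:pencil} verifies the hypothesis.

We turn to traces. For $B_1,\ldots,B_m\in\M_q(\mathbb C)$, the quantity
$\tr[(\sum_kB_k\otimes H_k^N)^q]$ is a polynomial of degree at most $q$ in the
entries of the $B_k$. Such a polynomial is determined by its values at a fixed
finite set of self-adjoint tuples. The convergence of moments in Lemma
\ref{lem:pencil} therefore extends to arbitrary $B_k$. Given $k_1,\ldots,k_q$,
choose $B_k=\sum_{j:k_j=k}e_je_{j+1}^*$ with indices modulo $q$. We obtain
\[
 \tr[H_{k_1}^N\cdots H_{k_q}^N]\to\tau(s_{k_1}\cdots s_{k_q})\qquad\text{a.s.},
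\]
and by linearity $\tr p(H^N)\to\tau(p(s))$ almost surely for every $p$.

Applying this to $(p^*p)^r$ gives
$\liminf_N\|p(H^N)\|\ge\tau((p(s)^*p(s))^r)^{1/2r}$. The right side tends to
$\|p(s)\|$ as $r\to\infty$, so the norms converge almost surely. Finally, Theorem
\ref{thm:main} and \eqref{eq:pisier} show that every moment of $\|H_k^N\|$ is
bounded uniformly in $N$. Both limits thus hold in $L^1$ as well.
\end{proof}

\section{Discussion and further questions}
\label{sec:disc}

\subsection{Constants and parameters}

The coefficient of $\chi(X)\sqrt{\log d}$ in \eqref{eq:explicit} is asymptotically
$2\sqrt2$, while diagonal matrices show that it cannot be less than $\sqrt2$. We
have not determined its optimal value.

The parameter $\chi(X)$ cannot be replaced by $\sigma_*(X)$, by
\cite[Proposition 8.2]{BBvH23}. An intermediate candidate is the parameter
$\kappa(X)$ of \cite{BKNPW26}. Its square is the largest eigenvalue of the block
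matrix in the definition of $\chi(X)$ for the single choice $B=\id$. Our proof
takes $B$ to be a Stieltjes transform, so it does not give the bound
$2\sigma(X)+6\kappa(X)\sqrt{\log d}$ of that paper. We do not know whether
\eqref{eq:question} holds with $\kappa(X)$ in place of $v(X)$.

\subsection{Dimension-free reverse bounds}

In the examples of Section \ref{sec:ex}, the logarithm comes from eigenvalues of
$X$ that fall outside $\spc(\Xf)$. In our lower bound on $\EE\|X\|$, it comes
instead from the polynomial estimate of Lemma \ref{lem:mass}. We do not know
whether $\EE\|X\|\ge\|\Xf\|-Cv(X)$ always holds.

\subsection{Sums of independent random matrices}

Let $X$ be a sum of independent centered self-adjoint matrices of norm at most
$L$. The universality principle of Brailovskaya and van Handel \cite{BrvH24}
compares $\spc(X)$ with the spectrum of the Gaussian matrix that has the same
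covariance, and Theorem \ref{thm:intro} applies to the latter. This comparison
introduces an error $L^{1/3}\sigma(X)^{2/3}(\log d)^{2/3}$, which again grows with
$\sigma(X)$. It would be interesting to know whether the expected Hausdorff
distance between $\spc(X)$ and $\spc(\Xf)$ is at most
$C\{v(X)\sqrt{\log d}+L\log d\}$. Our argument uses the heat equation
\eqref{eq:heat}, and does not extend directly to this setting.

\begin{thebibliography}{99}

\bibitem{AEK19}
O.~H. Ajanki, L.~Erd\H{o}s, and T.~Kr\"uger.
Stability of the matrix Dyson equation and random matrices with correlations.
\emph{Probab. Theory Related Fields}, 173:293--373, 2019.

\bibitem{AEK20}
J.~Alt, L.~Erd\H{o}s, and T.~Kr\"uger.
The Dyson equation with linear self-energy: spectral bands, edges and cusps.
\emph{Doc. Math.}, 25:1421--1539, 2020.

\bibitem{AEKS20}
J.~Alt, L.~Erd\H{o}s, T.~Kr\"uger, and D.~Schr\"oder.
Correlated random matrices: band rigidity and edge universality.
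\emph{Ann. Probab.}, 48:963--1001, 2020.

\bibitem{BBvH23}
A.~S. Bandeira, M.~T. Boedihardjo, and R.~van Handel.
Matrix concentration inequalities and free probability.
\emph{Invent. Math.}, 234:419--487, 2023.

\bibitem{BCSvH24}
A.~S. Bandeira, G.~Cipolloni, D.~Schr\"oder, and R.~van Handel.
Matrix concentration inequalities and free probability II. Two-sided bounds and
applications. arXiv:2406.11453, 2024.

\bibitem{BKNPW26}
A.~S. Bandeira, D.~Kunisky, P.~Nizi\'c-Nikolac, L.~Pesenti, and R.~Wang.
Matrix concentration and equivalent operators on Fock spaces.
arXiv:2610.01982, 2026.

\bibitem{BvH16}
A.~S. Bandeira and R.~van Handel.
Sharp nonasymptotic bounds on the norm of random matrices with independent
entries. \emph{Ann. Probab.}, 44:2479--2506, 2016.

\bibitem{BS98}
P.~Biane and R.~Speicher.
Stochastic calculus with respect to free Brownian motion and analysis on Wigner
space. \emph{Probab. Theory Related Fields}, 112:373--409, 1998.

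\bibitem{Boz91}
M.~Bo\.zejko.
A $q$-deformed probability, Nelson's inequality and central limit theorems.
In \emph{Nonlinear Fields: Classical, Random, Semiclassical}, pages 312--335.
World Scientific, 1991.

\bibitem{BrvH24}
T.~Brailovskaya and R.~van Handel.
Universality and sharp matrix concentration inequalities.
\emph{Geom. Funct. Anal.}, 34:1734--1838, 2024.

\bibitem{CIL92}
M.~G. Crandall, H.~Ishii, and P.-L. Lions.
User's guide to viscosity solutions of second order partial differential
equations. \emph{Bull. Amer. Math. Soc.}, 27:1--67, 1992.

\bibitem{HST06}
U.~Haagerup, H.~Schultz, and S.~Thorbj{\o}rnsen.
A random matrix approach to the lack of projections in
$C^*_{\rm red}(\mathbb F_2)$. \emph{Adv. Math.}, 204:1--83, 2006.

\bibitem{HT05}
U.~Haagerup and S.~Thorbj{\o}rnsen.
A new application of random matrices: $\mathrm{Ext}(C^*_{\rm red}(F_2))$ is not a
group. \emph{Ann. of Math.}, 162:711--775, 2005.

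\bibitem{Kat26}
T.~Kathuria.
A walk from free probability to matrix discrepancy I: Matrix Spencer.
arXiv:2609.18914, 2026.

\bibitem{Leh99}
F.~Lehner.
Computing norms of free operators with matrix coefficients.
\emph{Amer. J. Math.}, 121:453--486, 1999.

\bibitem{MS17}
J.~A. Mingo and R.~Speicher.
\emph{Free Probability and Random Matrices}. Springer, 2017.

\bibitem{NS06}
A.~Nica and R.~Speicher.
\emph{Lectures on the Combinatorics of Free Probability}.
Cambridge University Press, 2006.

\bibitem{Pis03}
G.~Pisier.
\emph{Introduction to Operator Space Theory}. Cambridge University Press, 2003.

\bibitem{Tro18}
J.~A. Tropp.
Second-order matrix concentration inequalities.
\emph{Appl. Comput. Harmon. Anal.}, 44:700--736, 2018.

\bibitem{WLZ26}
R.~Wang, L.~C. Lau, and H.~Zhou.
Derandomizing matrix concentration inequalities from free probability.
arXiv:2601.08111, 2026.

\end{thebibliography}

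\end{document}
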